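# Learning Ising Models in Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since Bresler's 2015 work, the best running time for learning a general bounded-degree Ising model on $p$ variables has been $\tilde O(p^2)$. For Markov random fields of order $t$, the best bound has been $\tilde O(p^t)$. We lower the exponent from $t$ to any constant above $\omega t/3$, where $\omega$ is the matrix multiplication exponent, while still using $O(\log p)$ samples. The result holds for every bounded-width model, with no assumption on temperature, degree or correlation decay. The new exponent equals the best one known for models with a *single* interaction, namely the light bulb problem and sparse parity with noise.

## 1. Introduction

### 1.1 The problem

Let $\Sigma=\{0,\dots,q-1\}$ with $q\ge2$, and let $p\ge t\ge2$. A *Markov random field (MRF) of order $t$* is a distribution on $\Sigma^p$ of the form
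$$\Pr(X=x)\propto e^{h(x)},\qquad h(x)=\sum_{1\le |I|\le t}\psi_I(x_I).$$
It has *width at most $\lambda$* if $\sum_{I\ni i}\|\psi_I\|_\infty\le\lambda$ for every $i$. Its *graph* joins $i\ne j$ if both lie in some $I$ with $\psi_I\not\equiv0$.

Write $x^{i\to a}$ for $x$ with coordinate $i$ set to $a$, and define
$$\Delta_{i,a}f(x)=f(x^{i\to a})-f(x^{i\to0}).$$
For $a\in(\Sigma\setminus\{0\})^I$, let $\Delta_{I,a}$ be the composition of the operators $\Delta_{i,a_i}$ over $i\in I$.

Call a set $I$ with $1\le|I|\le t$ *maximal* if $\psi_J\equiv0$ for all $J\supsetneq I$. In particular, every set of size $t$ is maximal. For maximal $I$, the function $\Delta_{I,a}h$ is a constant, which we denote by $\theta_{I,a}$. The model is *$\alpha$-identifiable* if every edge lies in a maximal set $I$ with $\max_a|\theta_{I,a}|\ge\alpha$.

These are the standard notions [KM17, HKM17, ZKKW20], up to normalization. For $\pm1$ spins and monomial potentials, $\theta_I$ is $2^{|I|}$ times the coefficient of the monomial on $I$. The *Ising model* is the case $t=q=2$. There $\theta_{\{i,j\}}=4A_{ij}$, where $A$ is the coupling matrix.

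The task is to recover the graph and the parameters $\theta_{I,a}$ from independent samples.

### 1.2 Previous results

In this subsection, all parameters other than $p$ are constants.

Bresler [Bre15] learned bounded-degree Ising models from $O(\log p)$ samples in time $\tilde O(p^2)$. Klivans and Meka [KM17] obtained the same time for bounded width, using $e^{O(\lambda)}\mathrm{poly}(1/\alpha)\log p$ samples. Wu, Sanghavi and Dimakis [WSD19] obtained such bounds by logistic regression. Exponential dependence on $\lambda$ is necessary [SW12].

For order $t$, the algorithms of [KM17] and of Hamilton, Koehler and Moitra [HKM17] take time $\tilde O(p^t)$. Gaitonde, Moitra and Mossel [GMM25] achieve $\tilde O(p^2)$ for bounded-degree models of every order, but they need a Glauber trajectory in place of independent samples.

The input has size only $\tilde O(p)$, and faster algorithms are known when there is just one interaction.

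- Finding a single edge is the *light bulb problem*. G. Valiant [Val15] solved it in time $O(p^{1.62})$. Karppa, Kaski and Kohonen [KKK18] improved the exponent to $2\omega/3$.
- Finding a single $t$-wise interaction contains *sparse parity with noise*. For large $t$, its best known exponent is $(\omega/3+\delta)t$ for any $\delta>0$ [Val15, KKK18].

Can general models be learned this fast? The question goes back to Bresler, who pointed out the connection with the light bulb problem (see also [KM17, §1.1]).

The algorithms just cited need most correlations to be small. In a general Ising model all pairs can be strongly correlated, and neighbors can be uncorrelated. Peixoto [Pei24] proposed a subquadratic reconstruction method, but it rests on a heuristic neighbor search. To our knowledge, no exponent below $t$ has been proved for the general problem, for any $t\ge2$.

### 1.3 Results

We count arithmetic operations, comparisons, random indices and evaluations of $\exp$ at unit cost.

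**Theorem 1.** Fix $t\ge2$ and $\delta\in(0,1]$. Given $\lambda\ge0$, $\alpha\in(0,1]$ and $\beta\in(0,1/2)$, put
$$\Gamma=(qe^{\lambda}/\alpha)^{Ct/\delta^2},$$
where $C$ is an absolute constant. There is a randomized algorithm that takes $O(\Gamma\log(p/\beta))$ samples from any order-$t$ MRF of width at most $\lambda$ and runs in time
$$O\!\left(\Gamma\, p^{(\omega/3+\delta)t}\log^{C}(1/\beta)\right).$$
With probability at least $1-\beta$, it outputs all of the following.

- **(a) Conditional laws.** For each $i$ and $a\ne0$, a function $f_{i,a}$ with $\Pr_X(|f_{i,a}(X)-\Delta_{i,a}h(X)|>\alpha)\le\alpha$.
- **(b) Parameters.** A table $\hat\theta$, listed by its nonzero entries, with $|\hat\theta_{I,a}-\theta_{I,a}|\le\alpha$ for every maximal $I$ and every $a$.
- **(c) Structure.** A graph that equals the graph of the model if the model is $\alpha$-identifiable.

The implied constants depend only on $t$ and $\delta$.

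The exponent of $p$ does not depend on $\lambda$, $\alpha$ or $q$. The table gives its value, up to an arbitrarily small additive constant.

| Model | Previous | New | With $\omega<2.372$ [ADV+25] | With $\omega\le 9/4$ [OAI26] |
|---|---|---|---|---|
| Ising and other pairwise models | $2$ | $2\omega/3$ | $1.582$ | $3/2$ |
| Order $t$ | $t$ | $\omega t/3$ | $0.791\,t$ | $3t/4$ |

Our proofs do not depend on a particular bound for $\omega$. Strassen's algorithm already gives exponent $1.88$ for Ising models. Section 6 shows that improving on $\omega t/3$ would improve the best known exponent for the light bulb problem or for sparse noisy parity.

### 1.4 Approach and credit

We start from an idea of Zhang, Kamath, Kulkarni and Wu [ZKKW20], who build on [TTZ15, WSD19]. They learn an MRF by running the Frank–Wolfe method on one logistic regression per node. Frank–Wolfe only has to *select* a large coordinate of the gradient, and it tolerates inexact selection. They spend this tolerance on differential privacy. We spend it on speed, by making the selections for all nodes together without computing the gradients.

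This takes two new steps.

1. **Gap search (Theorem 3).** For every node that has a gradient coordinate of size at least $\rho$, we find one of size more than $\tau=\rho^{O(1)}$. The exponent is essentially $\omega t/3$. Unlike the listing algorithms of [Val15, KKK18], ours needs no bound on the number of large coordinates.
2. **Frank–Wolfe on an inflated ball (Proposition 5).** A coordinate of size $\tau$ is far too weak for the usual analysis. We optimize over an $\ell_1$ ball of radius $2/\tau$ and allow steps toward the origin. The final error is then governed by $\rho$ and the norm of the *true* parameter, rather than by the radius.

The wide gap between $\rho$ and $\tau$ is what makes the exponent independent of the model. Selection with small additive error is an approximate nearest neighbor problem. For that problem, the known saving in the exponent vanishes with the error [Val15, ACW16], and this is unavoidable under SETH [Rub18].

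Several ingredients come from elsewhere.

- Lemma 2 is a multilinear form of Valiant's amplification and signed aggregation, with the Cartesian sampling of [KKK18].
- Inner product search was used inside greedy optimization in [DRT11, XSS21].
- Pensia [Pen24] and Iakovidis and Pensia [IP26] combine sampling with correlation detection in robust estimation, treating many moderate correlations as progress.
- Step 2 is in the spirit of agnostic boosting [KK09, Fel10].
- Section 5 adapts arguments of [KM17, WSD19].

**Conventions.** Fix an integer $K\ge1$ and a constant $\bar\omega>\omega$. Thus $\bar\omega\ge2$, and two $M\times M$ matrices can be multiplied in time $O(M^{\bar\omega})$. Rectangular products are computed by cutting them into square ones. Set
$$\gamma=(\bar\omega+1/K)\,t/3 .$$
Below, $P\ge2$ is a size parameter. The notation $\tilde O$ hides a fixed power of $\log(P/\beta)$ and constants depending on $t,K,\bar\omega$. Every call to a randomized subroutine uses fresh randomness.

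## 2. A test for blocks of correlations

Let $F_1,\dots,F_t$ be indexed families, each of at most $P$ vectors in $[-1,1]^n$. Vectors with different indices, or in different families, count as different members even if they are equal. An *entry* is a tuple $\mathbf v=(v_1,\dots,v_t)\in F_1\times\dots\times F_t$. Define
$$G(\mathbf v)=\frac1n\sum_{m=1}^n\prod_{l=1}^t v_l(m),$$
and call $|G(\mathbf v)|$ the *size* of the entry.

Partition each family into *blocks*. A *cell* is a product $B_1\times\dots\times B_t$ of one block from each family. Suppose every cell has at most $V$ entries, where $1\le V\le P^t$.

Given $\rho\in(0,1/2]$, call a cell *high* if it has an entry of size at least $\rho$. Call it *low* if all its entries have size at most $\rho^{K+1}$.

**The test with parameter $\rho$.** Put $\zeta=2^{-t-1}V^{-1/4}$. Let $k$ be the least positive integer with $\rho^{Kk}\le\zeta$, and set
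$$\varepsilon=\zeta\rho^k,\qquad d=\lceil2\varepsilon^{-2}\ln(8P^t/\beta)\rceil,\qquad \Theta=\rho^{2k}/4 .$$
Then $k=O(\log P)$. Minimality of $k$ gives $\rho^{-k}<\rho^{-1}\zeta^{-1/K}$, and therefore
$$d^2=\tilde O(\rho^{-4}V^{1+1/K}).\tag{1}$$

For $z\in[n]^k$, write $v[z]=\prod_{j=1}^k v(z_j)$. Draw $z^1,\dots,z^d,\tilde z^1,\dots,\tilde z^d$ independently and uniformly from $[n]^k$.

One *trial* draws an independent uniform sign $s(v)$ for every member of every family. It defines a $d\times d$ matrix for each block and a number for each cell:
$$Y_B[u,u']=\sum_{v\in B}s(v)\,v[z^u]\,v[\tilde z^{u'}],$$
$$Z(B_1,\dots,B_t)=\frac1{d^2}\sum_{u,u'}\prod_{l=1}^tY_{B_l}[u,u'].\tag{2}$$
Note that $Y_B$ is the product of a $d\times|B|$ matrix and a $|B|\times d$ matrix. Each entry of those two matrices costs $O(\log P)$ to compute.

Run $r=\lceil 2^{2t+3}\ln(2P^t/\beta)\rceil$ trials with the same $z^u,\tilde z^u$. A cell *fires* if $|Z|\ge\Theta$ in at least $2^{-t-1}r$ trials. An empty cell has $Z=0$ and never fires.

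**Lemma 2.** With probability at least $1-\beta$, every high cell fires and no low cell fires.

*Proof.* Let $H(\mathbf v)=d^{-1}\sum_u\prod_l v_l[z^u]$, and define $\tilde H$ in the same way from the $\tilde z^u$. Each is an average of $d$ independent variables in $[-1,1]$ with mean $G(\mathbf v)^k$. By Hoeffding's inequality, with probability at least $1-\beta/2$, both are within $\varepsilon$ of $G(\mathbf v)^k$ for all entries. Condition on such a choice of the $z^u,\tilde z^u$.

Expanding (2) gives
$$Z=\sum_{\mathbf v\in\text{cell}}H(\mathbf v)\tilde H(\mathbf v)\prod_l s(v_l).$$

In a low cell, $|G(\mathbf v)|^k\le\rho^k\rho^{Kk}\le\varepsilon$, so $|H\tilde H|\le4\varepsilon^2$. The sign products of distinct entries are orthonormal. Hence $\mathbb E Z^2\le16V\varepsilon^4$, and
$$\Pr(|Z|\ge\Theta)\le256\,V\zeta^4=2^{4-4t}\le2^{-t-2}.$$

In a high cell, fix an entry $\mathbf v$ of size at least $\rho$. Then $|H(\mathbf v)\tilde H(\mathbf v)|\ge(\rho^k-\varepsilon)^2\ge\Theta$. Condition on all signs except $s(v_1),\dots,s(v_t)$. Now $Z$ is a multilinear polynomial in these $t$ signs, with top coefficient $H(\mathbf v)\tilde H(\mathbf v)$. That coefficient is an average of $\pm Z$ over the $2^t$ sign patterns. So some pattern has $|Z|\ge\Theta$, and $\Pr(|Z|\ge\Theta)\ge2^{-t}$.

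By Hoeffding's inequality over the trials, a given high or low cell is misclassified with probability at most $\exp(-2r\,2^{-2t-4})\le\beta/(2P^t)$. There are at most $P^t$ nonempty cells, so a union bound finishes the proof. ∎

## 3. Gap search

Call the members of $F_1$ *rows*. An entry $\mathbf v$ belongs to the row $v_1$.

**Theorem 3.** Let $F_1,\dots,F_t$ be arbitrary families of $P$ vectors in $[-1,1]^n$. Let $\rho\in(0,1/2]$ and $\tau=\rho^{(K+1)^2}$. In time $\tilde O(n\tau^{-4}P^\gamma)$ one can return, for each row, either an entry of that row of size more than $\tau$ or the symbol $\bot$. With probability at least $1-\beta$, no row that has an entry of size at least $\rho$ receives $\bot$.

To *scan* a cell is to compute all its entries directly. Every returned entry will be found by a scan, so it always has size more than $\tau$.

### 3.1 Proof for $t\ge3$

Let $M=P^{t/3}\ge P$ and $j=\lceil t/3\rceil$. Choose $e_1,\dots,e_t\in[0,1]$ with
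$$e_1=1,\qquad \sum_{l\le j}e_l=\sum_{l>j}e_l=t/3 .$$
This is possible because $1\le t/3\le j$ and $t-j=\lfloor2t/3\rfloor\ge t/3$.

Split $F_l$ into at most $\lceil P^{e_l}\rceil$ blocks, each with at most $\lceil P^{1-e_l}\rceil$ members. Each row is then its own block, and we can take $V=O(M)$. Run the test with parameter $\rho$. By (1), $d^2=\tilde O(\rho^{-4}M^{1+1/K})$.

For each row that has a fired cell, scan one such cell. Return an entry of size more than $\tau$ if the scan finds one. All remaining rows receive $\bot$.

*Correctness.* Assume the conclusion of Lemma 2. A row with an entry of size at least $\rho$ has a fired cell. Every fired cell contains an entry of size more than $\rho^{K+1}\ge\tau$.

*Time.* Computing all the matrices $Y_B$ directly costs $\tilde O(Pd^2)$.

In each trial, form the matrix whose entry at $((B_1,\dots,B_j),(u,u'))$ is $\prod_{l\le j}Y_{B_l}[u,u']$. Form the analogous matrix for $l>j$. Both have dimensions $O(M)\times d^2$. The first times the transpose of the second lists all the values $d^2Z$, and this product costs $O(\lceil d^2/M\rceil M^{\bar\omega})$.

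The scans cost $O(nPM)\le O(nM^2)$. The total is $\tilde O(n\rho^{-4}M^{\bar\omega+1/K})$, and $M^{\bar\omega+1/K}=P^\gamma$. ∎

### 3.2 Proof for $t=2$

Here several rows must share a block. A single row can then make all the cells of its block fire, which hides the other rows. Scanning one cell per row would also be too slow. We handle both issues with two scales and a halving argument.

Let $g=\lceil P^{1/3}\rceil$ and $\sigma=\rho^{K+1}$, so that $\tau=\sigma^{K+1}$. Split each family into at most $g^2$ blocks of at most $g$ members. We write $A$ for blocks of $F_1$ and $B$ for blocks of $F_2$.

Initially every row is *active*, and each $A$ has a list $\mathcal L_A$ containing all blocks $B$. Let $r_0=\lceil\log_2P\rceil+1$ and $\beta'=\beta/(3r_0)$. Perform $r_0$ rounds of the following steps, running each test with failure probability $\beta'$.

1. **Coarse test.** Run the test with parameter $\rho$ and $V=g^2$ on the cells $(\text{active rows of }A)\times B$. Delete $B$ from $\mathcal L_A$ if this cell does not fire.
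2. **Sample.** From each nonempty $\mathcal L_A$, draw $N=\lceil2g\ln(P/\beta')\rceil$ blocks uniformly with replacement.
3. **Fine test.** Run the test with parameter $\sigma$ and $V=g$ on the cells $\{v\}\times B$. Evaluate only those cells for which $v\in A$ is active and $B$ was drawn for $A$.
4. **Scan.** For each active row with a fired cell in step 3, scan one such cell. If it contains an entry of size more than $\tau$, return that entry and deactivate the row.

Rows that are still active at the end receive $\bot$.

*Correctness.* Consider a round and a block $A$. Let $\mathcal L$ be its list after step 1, and suppose $\mathcal L$ is nonempty. For an active row $v\in A$, define
$$\mathcal L(v)=\{B\in\mathcal L:\ \{v\}\times B\text{ has an entry of size more than }\sigma\}.$$
If $|\mathcal L(v)|\ge|\mathcal L|/(2g)$, then step 2 misses $\mathcal L(v)$ with probability at most $e^{-N/(2g)}\le\beta'/P$. So, with probability at least $1-3r_0\beta'=1-\beta$, no such miss ever occurs and all the tests satisfy Lemma 2. Assume this from now on.

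Suppose step 2 hits $\mathcal L(v)$. Then some evaluated cell of $v$ is high for the fine test, so it fires. The fired cell chosen in step 4 is not low, so it contains an entry of size more than $\sigma^{K+1}=\tau$. Hence $v$ is deactivated.

It follows that every row $v\in A$ that survives the round has $|\mathcal L(v)|<|\mathcal L|/(2g)$. There are at most $g$ such rows, so the union of their sets $\mathcal L(v)$ contains fewer than $|\mathcal L|/2$ blocks. Every other block of $\mathcal L$ gives a low cell in the next coarse test and is deleted.

Thus each nonempty list shrinks by more than half from one coarse test to the next. The lists start with at most $P$ blocks, so all of them are empty at the end.

Finally, suppose a row $v\in A$ stays active throughout and has an entry of size at least $\rho$ in $\{v\}\times B$. Then the corresponding coarse cell is high in every round, so $B$ is never deleted from $\mathcal L_A$. This is a contradiction.

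*Time per round.* In step 1, (1) gives $d^2=\tilde O(\rho^{-4}g^{2+2/K})$.

- Each of the $O(g^2)$ matrices $Y_B$ or $Y_A$ is a $d\times g\times d$ product, costing $O(\lceil d/g\rceil^2g^{\bar\omega})$. Together they cost $\tilde O(\rho^{-4}g^{2+\bar\omega+2/K})$.
- All the values $Z$ of a trial come from one $g^2\times d^2\times g^2$ product, costing $\tilde O(\rho^{-4}g^{2\bar\omega+2/K})$.

In step 3, (1) gives $d^2=\tilde O(\sigma^{-4}g^{1+1/K})$.

- Computing all the block matrices directly costs $\tilde O(Pd^2)=\tilde O(\sigma^{-4}g^{4+1/K})$.
- For each $A$, the required values $Z$ come from one $g\times d^2\times N$ product, where $N=\tilde O(g)$. Over all $A$, this costs $\tilde O(\sigma^{-4}g^{2+\bar\omega+1/K})$.

Maintaining the lists, sampling and scanning cost $\tilde O(ng^4)$. Since $\bar\omega\ge2$, every term is $\tilde O(n\tau^{-4}g^{2\bar\omega+2/K})=\tilde O(n\tau^{-4}P^\gamma)$. There are $O(\log P)$ rounds. ∎

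## 4. Solving all the regressions together

From now on, $P=pq+1$. Fix data $x^1,\dots,x^n\in\Sigma^p$. This section makes no assumption about how the data were generated.

A *task* is a pair $(i,a)$ with $i\in[p]$ and $a\in\Sigma\setminus\{0\}$. Its *label* is
$$y(x)=\mathbf 1[x_i=a]-\mathbf 1[x_i=0].$$
Its *features* are the indicators $\phi(x)=\mathbf 1[x_S=b]$, where $S\subseteq[p]\setminus\{i\}$, $|S|\le t-1$ and $b\in\Sigma^S$. There are at most $P$ tasks, and each has at most $P^{t-1}$ features.

For a weight vector $w$ indexed by the features of a task, put
$$f_w=\sum_\phi w_\phi\phi,\qquad \ell(u,y)=\ln(1+e^{-yu}),\qquad \hat L(w)=\frac1n\sum_m\ell(f_w(x^m),y(x^m)).$$
For $y\in\{-1,0,1\}$, the loss is nonnegative and convex in $u$. It satisfies $\ell(0,y)=\ln2$, $|\partial_u\ell|\le1$ and $\partial_u^2\ell\le1/4$.

The gradient has coordinates
$$\nabla_\phi\hat L(w)=\frac1n\sum_m v(m)\phi(x^m),\qquad v(m)=\partial_u\ell(f_w(x^m),y(x^m)).\tag{3}$$
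We call $v\in[-1,1]^n$ the *residual vector* of the task. As before, let $\rho\in(0,1/2]$ and $\tau=\rho^{(K+1)^2}$.

**Lemma 4 (selection).** Given the residual vectors of all tasks, in time $\tilde O(n\tau^{-4}P^\gamma)$ one can return for each task either a feature with $|\nabla_\phi\hat L(w)|>\tau$ or $\bot$. With probability at least $1-\beta$, every task that receives $\bot$ has $\|\nabla\hat L(w)\|_\infty<\rho$.

*Proof.* We must prevent a task from selecting its own variable. Choose $U\subseteq[p]$ uniformly at random. Let $F_1$ consist of the residual vectors of the tasks $(i,a)$ with $i\in U$. Let each of $F_2,\dots,F_t$ consist of the all-ones vector and the vectors $(\mathbf 1[x_j^m=b])_{m\le n}$ for $j\notin U$ and $b\in\Sigma$. Pad the families with zero vectors and apply Theorem 3.

A coordinatewise product of members of $F_2,\dots,F_t$ is either zero or the vector of values of a feature whose variables avoid $U$. By (3), every returned entry therefore gives a valid feature with $|\nabla_\phi\hat L|>\tau$.

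Conversely, a feature of task $(i,a)$ on the variables $S$ appears as an entry whenever $i\in U$ and $S\cap U=\emptyset$. This has probability at least $2^{-t}$.

Repeat the procedure $\lceil2^t\ln(2P/\beta)\rceil$ times, giving the searches total failure probability $\beta/2$. Return $\bot$ for a task only if no repetition finds a feature for it. For each task with $\|\nabla\hat L\|_\infty\ge\rho$, fix one feature attaining the norm. With probability at least $1-\beta/2$, each of these features appears in some repetition. The claim follows. ∎

**Proposition 5.** Let $R=2/\tau$ and $T=\lfloor2R^2/\rho^2\rfloor+1$. In time $\tilde O(n\tau^{-O(1)}P^\gamma)$ one can compute, for every task, a vector $w$ with $\|w\|_1\le R$ and at most $T$ nonzero coordinates. With probability at least $1-\beta$, every task satisfies
$$\hat L(w)\le\hat L(w')+\rho\,(1+\|w'\|_1)\qquad\text{for all }w'.\tag{4}$$

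*Proof.* Start every task at $w=0$ and run $T$ rounds. In each round, call Lemma 4 once, with failure probability $\beta/T$. Each task that has not yet stopped computes $c=\langle\nabla\hat L(w),w\rangle$ and follows the first rule that applies.

1. If $c>\rho$, set $s=0$.
2. If a feature $\phi$ was returned, set $s=-R\,\mathrm{sign}(\nabla_\phi\hat L(w))\,\mathbf e_\phi$, where $\mathbf e_\phi$ is the coordinate vector.
3. Otherwise, stop and output $w$.

Under rules 1 and 2, take the Frank–Wolfe step $w\leftarrow w+\mu(s-w)$ with $\mu=\rho/R^2$. This preserves $\|w\|_1\le R$ and adds at most one nonzero coordinate.

*Every step makes progress.* Convexity gives $c\ge\hat L(w)-\hat L(0)\ge-1$. Under rule 1, $\langle\nabla\hat L(w),w-s\rangle=c>\rho$. Under rule 2,
$$\langle\nabla\hat L(w),w-s\rangle=c+R\,|\nabla_\phi\hat L(w)|>-1+R\tau=1\ge\rho .$$
In both cases $|f_s-f_w|\le2R$ pointwise. Since $\partial_u^2\ell\le1/4$,
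$$\hat L(w+\mu(s-w))\le\hat L(w)-\mu\rho+\frac{\mu^2R^2}{2}=\hat L(w)-\frac{\rho^2}{2R^2}.$$
The loss starts at $\ln2$ and is nonnegative, so no task can take $T$ steps. Hence every task stops within $T$ rounds.

*Stopping certifies (4).* Assume all calls to Lemma 4 succeed. When a task stops, $c\le\rho$ and $\|\nabla\hat L(w)\|_\infty<\rho$. By convexity,
$$\hat L(w)-\hat L(w')\le\langle\nabla\hat L(w),w-w'\rangle\le\rho+\rho\|w'\|_1 .$$

*Time.* Store each $w$ sparsely. The residual vectors, the values $c$ and the signs in rule 2 cost $O(PnT)$ per round. Since $T=O(\tau^{-4})$, the bound follows from Lemma 4. ∎

The radius $R$ does not appear in (4). It affects only the running time and, in the next section, the number of samples.

## 5. Proof of Theorem 1

Let $X$ follow an order-$t$ MRF of width at most $\lambda$, and put $\kappa=e^{-2\lambda}/q$.

Changing one coordinate changes $h$ by at most $2\lambda$. Hence $\Pr(X_i=a\mid X_{-i})\ge\kappa$ for all $i$ and $a$. By averaging, the same bound holds conditionally on any subset of the other coordinates. The chain rule then gives
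$$\Pr(X_S=b\mid X_{[p]\setminus S})\ge\kappa^{|S|}\qquad\text{for all }S\text{ and }b.\tag{5}$$

### 5.1 Two lemmas

**Lemma 6.** For every $f:\Sigma^p\to\mathbb R$, every $S$ and $a$, and every $\xi>0$,
$$\Pr\big(|\Delta_{S,a}f(X)|>2^{|S|}\xi\big)\le\kappa^{-|S|}\Pr\big(|f(X)|>\xi\big).$$

*Proof.* The value $\Delta_{S,a}f(x)$ depends only on the coordinates outside $S$. It is a signed sum of $2^{|S|}$ values of $f$, taken at points that agree with $x$ outside $S$. If its absolute value exceeds $2^{|S|}\xi$, then $|f|>\xi$ at one of those points. By (5), that point has conditional probability at least $\kappa^{|S|}$. ∎

Fix a task $(i,a)$, and let $L(w)=\mathbb E\,\ell(f_w(X),y(X))$. Expanding each $\Delta_{i,a}\psi_I$ in indicators shows that $\Delta_{i,a}h=f_{w^*}$ for some $w^*$ with
$$\|w^*\|_1\le\Lambda:=2\lambda q^{t-1}.$$
Also, $|f_{w^*}|\le2\lambda$ pointwise.

**Lemma 7.** For every $w$ and every $\xi\in(0,1]$,
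$$L(w)-L(w^*)\ge\frac{\kappa^2\xi^2}{6}\,\Pr\big(|f_w(X)-f_{w^*}(X)|>\xi\big).$$

*Proof.* Condition on $X_{-i}$. This fixes $u=f_w(X)$ and $u^*=f_{w^*}(X)$. If $y=0$, the two losses agree. The event $y\ne0$ has conditional probability at least $2\kappa$.

Let $\Phi(u)=\ln(1+e^u)$. Given $y\neq0$, we have $y=1$ with probability $\Phi'(u^*)$. The expected difference of the losses is then
$$D(u)=\Phi(u)-\Phi(u^*)-\Phi'(u^*)(u-u^*).$$
This is nonnegative, and it increases as $u$ moves away from $u^*$ in either direction.

For $|z-u^*|\le1$, we have $\Phi''(z)\ge e^{-|z|}/4\ge e^{-2\lambda-1}/4$. So $|u-u^*|>\xi$ implies $D(u)\ge e^{-2\lambda-1}\xi^2/8$. Multiply by $2\kappa$, use $e^{-2\lambda}\ge2\kappa$ and $2e<6$, and average over $X_{-i}$. ∎

### 5.2 Parameters and part (a)

Take $K=\lceil1/\delta\rceil$ and $\bar\omega=\omega+\delta$, so that $\gamma\le(\omega+2\delta)t/3$. Set
$$\xi=\frac{\alpha}{2^{t+1}},\qquad \nu=\frac{\alpha\kappa^t}{8},\qquad \rho=\frac{\kappa^2\xi^2\nu}{6(3+\Lambda)} .$$
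Define $\tau$, $R$ and $T$ as in Section 4. Note that $R\ge1/\rho\ge\Lambda$. Draw
$$n=\lceil25R^2\rho^{-2}\ln(6P^t/\beta)\rceil$$
samples, and apply Proposition 5 with failure probability $\beta/3$.

We first compare $\hat L$ with $L$. The class $\{f_w:\|w\|_1\le R\}$ has Rademacher complexity at most $R\sqrt{2\ln(2P^{t-1})/n}$. The loss is 1-Lipschitz. By symmetrization and contraction, each of the two quantities $\sup_{\|w\|_1\le R}\pm(L(w)-\hat L(w))$ has expectation at most twice this bound [SB14, Lemmas 26.2, 26.9 and 26.11].

Changing one sample changes each supremum by at most $2R/n$. Apply McDiarmid's inequality and take a union bound over tasks and signs. With probability at least $1-\beta/3$, every task satisfies
$$\sup_{\|w\|_1\le R}|L(w)-\hat L(w)|\le2R\sqrt{\frac{2\ln(2P^{t-1})}{n}}+R\sqrt{\frac{2\ln(6P/\beta)}{n}}\le\rho .$$

Together with (4) for $w'=w^*$, this gives $L(w)-L(w^*)\le\rho(3+\Lambda)$ for the computed vector $w$. Output $f_{i,a}=f_w$. By Lemma 7,
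$$\Pr_X\big(|f_{i,a}(X)-\Delta_{i,a}h(X)|>\xi\big)\le\nu\qquad\text{for every task }(i,a).\tag{6}$$
This proves (a). Fix functions $f_{i,a}$ satisfying (6), and draw $n'=O(\kappa^{-2t}\log(P^t/\beta))$ fresh samples, with a sufficiently large implied constant.

### 5.3 Part (b)

For $1\le|I|\le t$ and $a\in(\Sigma\setminus\{0\})^I$, let $i=\min I$ and $S=I\setminus\{i\}$. Define $\hat\theta_{I,a}$ to be the median of $\Delta_{S,a_S}f_{i,a_i}$ over the fresh samples.

If $I$ is maximal, then
$$\Delta_{S,a_S}f_{i,a_i}-\theta_{I,a}=\Delta_{S,a_S}\big(f_{i,a_i}-\Delta_{i,a_i}h\big).$$
We have $2^{|S|}\xi\le\alpha$. By Lemma 6 and (6), this difference exceeds $\alpha$ in absolute value with probability at most $\kappa^{-|S|}\nu\le1/8$.

There are at most $P^t$ pairs $(I,a)$. By Hoeffding's inequality, with probability at least $1-\beta/6$, the median is within $\alpha$ of $\theta_{I,a}$ for every maximal $I$ and every $a$.

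### 5.4 Part (c)

For $i<j$ and $a,b\ne0$, put
$$E=\Delta_{j,b}\Delta_{i,a}h,\qquad \hat E=\Delta_{j,b}f_{i,a}.$$
Declare $\{i,j\}$ an edge if, for some $a$ and $b$, at least a $\kappa^{t-2}/2$ fraction of the fresh samples have $|\hat E|>2\xi$.

By Lemma 6 and (6),
$$\Pr(|\hat E(X)-E(X)|>2\xi)\le\nu/\kappa\le\kappa^{t-2}/8.\tag{7}$$

If $\{i,j\}$ is not an edge, then $E\equiv0$ for all $a,b$. So $\Pr(|\hat E|>2\xi)\le\kappa^{t-2}/8$.

If $\{i,j\}$ is an edge, identifiability gives a maximal set $I\supseteq\{i,j\}$ and an assignment $c$ with $|\theta_{I,c}|\ge\alpha$. Take $a=c_i$, $b=c_j$ and $S=I\setminus\{i,j\}$. Then $\Delta_{S,c_S}E$ is the constant $\theta_{I,c}$, and
$$|\theta_{I,c}|>\alpha/2\ge2^{|S|}\cdot4\xi .$$
Lemma 6 gives $\Pr(|E|>4\xi)\ge\kappa^{t-2}$. By (7), $\Pr(|\hat E|>2\xi)\ge7\kappa^{t-2}/8$.

There are at most $P^2$ choices of $(i,j,a,b)$. By Hoeffding's inequality, with probability at least $1-\beta/6$, all the empirical fractions are within $\kappa^{t-2}/4$ of their means. The declared graph is then correct.

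The total failure probability is at most $\beta/3+\beta/3+\beta/6+\beta/6=\beta$.

### 5.5 Samples and time

The function $\Delta_{S,b}f_{i,a}$ vanishes unless $S$ is contained in the variable set of one of the at most $T$ features used by $f_{i,a}$. Parts (b) and (c) therefore need to examine only $O(q^tT)$ differences per task. All other estimates are zero, and all other pairs are declared non-edges. This work takes time $O(Pq^tT^2n')$.

Finally, $1/\rho\le(qe^\lambda/\alpha)^{O(t)}$, so $1/\tau\le(qe^\lambda/\alpha)^{O(t/\delta^2)}$. This gives the stated bound on $n+n'$.

The time bound follows from Proposition 5 and $P^\gamma\le(2q)^{\gamma}p^{(\omega+2\delta)t/3}$. The spare factor $p^{\delta t/3}$ absorbs the powers of $\log p$. The time bound holds for every input and every outcome of the random choices. ∎

## 6. Consequences and limits

**Private structure learning.** Zhang et al. [ZKKW20, Lemma 6.1] use the following consequence of the stable-mode mechanism. Suppose an algorithm outputs a fixed answer with probability at least $2/3$. Run it on $O(\epsilon^{-1}\log(1/\delta_0))$ disjoint batches and privately release the most frequent output. The result is $(\epsilon,\delta_0)$-differentially private, and it is correct with probability at least $1-\delta_0$.

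Apply this to Theorem 1(c), with $\epsilon\le1$ and $\delta_0\le1/3$. Private structure learning then also has exponent $(\omega/3+\delta)t$. The samples and time grow by a factor that is nearly linear in the number of batches.

**A smaller exponent would speed up noisy parity.** The following is a variant of the known reduction (see [KM17]). In sparse parity with noise, $x$ is uniform in $\{\pm1\}^p$ and $S$ is an unknown set of size $t$. The label $y$ equals $\prod_{j\in S}x_j$ with probability $(1+\tanh b)/2$, for a constant $b>0$. The joint law is therefore proportional to $\exp(b\,y\prod_{j\in S}x_j)$.

Choose $U\subseteq[p]$ uniformly, once for all samples. Set $z_j=yx_j$ for $j\in U$ and $z_j=x_j$ otherwise. The map $(x,y)\mapsto(z,y)$ is a bijection.

With probability $1/2$, the number $|S\cap U|$ is odd. In that case $z$ has law proportional to $\exp(b\prod_{j\in S}z_j)$. This is an order-$t$ MRF of width $b$ whose graph is the clique on $S$, so a structure learner recovers $S$. For $t=2$, this MRF is exactly the light bulb distribution.

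Hence any exponent below $\omega t/3$ in Theorem 1 would also improve the best known exponent for these single-interaction problems.

**What we do not prove.** We prove no unconditional lower bound on the running time. Our sample bound for Ising models has the usual form $e^{O(\lambda)}\mathrm{poly}(1/\alpha)\log p$, but its exponents are larger than those of the quadratic-time algorithms, and they grow as $\delta\to0$. The light bulb algorithm of [KKK18] has a tradeoff of the same kind.

## References

- [ACW16] J. Alman, T. Chan, R. Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.
- [ADV+25] J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. More asymmetry yields faster matrix multiplication. SODA 2025.
- [Bre15] G. Bresler. Efficiently learning Ising models on arbitrary graphs. STOC 2015.
- [DRT11] I. Dhillon, P. Ravikumar, A. Tewari. Nearest neighbor based greedy coordinate descent. NIPS 2011.
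- [Fel10] V. Feldman. Distribution-specific agnostic boosting. ICS 2010.
- [GMM25] J. Gaitonde, A. Moitra, E. Mossel. Bypassing the noisy parity barrier: learning higher-order Markov random fields from dynamics. STOC 2025.
- [HKM17] L. Hamilton, F. Koehler, A. Moitra. Information theoretic properties of Markov random fields, and their algorithmic applications. NIPS 2017.
- [IP26] G. Iakovidis, A. Pensia. Fast algorithms for sparse PCA and robust sparse estimation. arXiv:2609.09701.
- [KK09] A. Kalai, V. Kanade. Potential-based agnostic boosting. NIPS 2009.
- [KKK18] M. Karppa, P. Kaski, J. Kohonen. A faster subquadratic algorithm for finding outlier correlations. ACM Trans. Algorithms 14, 2018.
- [KM17] A. Klivans, R. Meka. Learning graphical models using multiplicative weights. FOCS 2017.
- [OAI26] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2026. See also the exposition by A. Amanov, M. van den Berg and J. Zuiddam, arXiv:2610.30054.
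- [Pei24] T. Peixoto. Scalable network reconstruction in subquadratic time. arXiv:2401.01404.
- [Pen24] A. Pensia. A sub-quadratic time algorithm for robust sparse mean estimation. ICML 2024.
- [Rub18] A. Rubinstein. Hardness of approximate nearest neighbor search. STOC 2018.
- [SB14] S. Shalev-Shwartz, S. Ben-David. *Understanding Machine Learning*. Cambridge University Press, 2014.
- [SW12] N. Santhanam, M. Wainwright. Information-theoretic limits of selecting binary graphical models in high dimensions. IEEE Trans. Inform. Theory 58, 2012.
- [TTZ15] K. Talwar, A. Thakurta, L. Zhang. Nearly-optimal private LASSO. NIPS 2015.
- [Val15] G. Valiant. Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. J. ACM 62, 2015.
- [WSD19] S. Wu, S. Sanghavi, A. Dimakis. Sparse logistic regression learns all discrete pairwise graphical models. NeurIPS 2019.
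- [XSS21] Z. Xu, Z. Song, A. Shrivastava. Breaking the linear iteration cost barrier for some well-known conditional gradient methods using MaxIP data-structures. NeurIPS 2021.
- [ZKKW20] H. Zhang, G. Kamath, J. Kulkarni, Z. S. Wu. Privately learning Markov random fields. ICML 2020.
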